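\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\HH}{\operatorname{HH}}
\newcommand{\THH}{\operatorname{THH}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Perf}{\operatorname{Perf}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\lra}{\longrightarrow}

\begin{document}

\title{Lifting hypersurfaces to the sphere spectrum}
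\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{14F08, 14J32, 14J70, 16E40, 55P43}

\begin{abstract}
Let $f=0$ be a smooth projective hypersurface of dimension $d$ over the Witt
vectors of a perfect field of characteristic $p$. We compute the first obstruction
to defining its derived category over the sphere spectrum, in terms of the
class of the $p$-derivative $\delta(f)$ in the Jacobian ring. For $d\leq 2p-2$
this solves the lifting problem completely. For instance, at $p=3$ the Fermat
quintic threefold lifts to the sphere, and the general quintic does not.
\end{abstract}

\maketitle

\section*{Introduction}

By work of Mathew \cite{Mathew 2020} and Kaledin, Konovalov and Magidson
\cite{KKM 2019}, a smooth proper dg category over $\ZZ[1/N]$ is defined over the
sphere spectrum as soon as enough further primes are inverted. This is one way to
explain the degeneration of the noncommutative Hodge--de Rham spectral sequence.
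It applies to derived categories of varieties. For a variety of dimension $d$, the
obstruction groups vanish at all primes $p>d$.

Which varieties are defined over the sphere at the remaining primes? Projective
spaces are \cite{SAG}. In the other direction, Schw\"anzl, Vogt and Waldhausen
\cite{SVW 1999} showed that the Gaussian integers do not lift. Moreover, liftings
to ring spectra force degeneration statements in characteristic $p$, see
\cite{Mathew 2020} and \cite{Devalapurkar 2023}, and Petrov \cite{Petrov 2023}
found a variety over the Witt vectors for which degeneration fails modulo $p$.
Neither ramification nor failure of degeneration occurs for smooth hypersurfaces.
As far as we know, the question was open already for quintic threefolds.

In this paper we treat the case of hypersurfaces. The method is to vary the
lifting from characteristic $p$ to the Witt vectors $W$. If one moves it modulo $p^2$
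in the direction of a Kodaira--Spencer class $\kappa$, then the first obstruction
moves by a universal multiple of $\kappa^p$. B\"okstedt's periodicity theorem shows
that this multiple is nonzero. The obstruction itself can then be read off at
Teichm\"uller points.

To state the main result, let $X$ be a smooth projective hypersurface over $W$ of
dimension $d\geq p$, with equation $f$. Put
$\delta(f)=(f^\sigma(x^p)-f(x)^p)/p$, where $\sigma$ is the Frobenius of $W$.
For $d\leq 2p-2$ we prove that \emph{the derived category of $X$ lifts to the
sphere if and only if $\delta(f)$ lies in the ideal generated by $p$, $f$ and the
partial derivatives of $f$}. Together with the easy case $d<p$, this covers
surfaces at all primes, and threefolds and fourfolds at all odd primes. For
$d>2p-2$ we prove that the condition is necessary whenever $X$ is not Fano.
We do not know whether it is sufficient in that range.

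As an application, we show that general Calabi--Yau hypersurfaces, and general
hypersurfaces of large degree, fail to lift at every prime $p\leq d$ that does not
divide the degree. In the Dwork pencil of quintics at $p=3$, the members that
lift are those whose parameter is a Teichm\"uller element modulo $9$.

There are four sections. Section 1 defines the obstruction class. Section 2
describes how it varies, and deduces that a regular scheme with bad reduction
never lifts. Section 3 embeds a graded piece of the Jacobian ring into Hochschild
cohomology. Section 4 contains the criterion and the examples.

\section{Categories over spherical Witt vectors}

Let $k$ be a perfect field of characteristic $p>0$, and $W=W(k)$. We write $\Sph$
for the spherical Witt vectors of $k$, see \cite{Elliptic II}, Example 5.2.7. This is
a connective $p$-complete $E_\infty$-ring whose homotopy groups are the stable stems
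tensored with $W$. For $k=\FF_p$ it is the $p$-complete sphere spectrum. Its first
nonzero higher homotopy group is $\pi_{2p-3}\Sph\simeq k$. The next one sits in
degree $4p-5$ if $p$ is odd, and in degree $2$ if $p=2$ \cite{Toda 1962}.

All tensor and fiber products are derived. For an $E_\infty$-ring $R$, an
\emph{$R$-linear category} is a small idempotent complete stable $\infty$-category
$\cD$ with an action of $\Perf(R)$. We pass to ind-completions without comment. The
Hochschild cohomology $\HH^*(\cD/R)$ is the graded endomorphism ring of the identity,
regarded as an $R$-linear functor. For a morphism $Y\to Z$ of quasicompact separated
schemes, the $Z$-linear version for $\Perf(Y)$ is
$\HH^*(Y/Z)=\Ext^*_{Y\times_ZY}(\cO_Y,\cO_Y)$, by \cite{BFN 2010}.

We say that a $W$-linear category $\cC$ \emph{lifts to the sphere} if
$\cC\simeq\cD\otimes_\Sph W$ for some $\Sph$-linear category $\cD$. A $W$-scheme $X$
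lifts to the sphere if $\Perf(X)$ does. No monoidal structure on $\cD$ is required.

Let $R$ be a connective augmented $E_\infty$-algebra over $k$, and $\cD$ an $R$-linear
category. An element of $\HH^*(k/R)=\Ext^*_{k\otimes_Rk}(k,k)$ is an endomorphism of
the identity of the $R$-linear category $\Perf(k)$. Applying $\cD\otimes_R-$ and
retaining only $k$-linearity, we get a homomorphism of graded $k$-algebras
$$
\rho_\cD\colon\HH^*(k/R)\lra\HH^*((\cD\otimes_Rk)/k).
$$
A map $v\colon R'\to R$ of augmented algebras gives a restriction
$v^*\colon\HH^*(k/R)\to\HH^*(k/R')$.

\begin{lemma}\label{base change}
If $\cD=\cD'\otimes_{R'}R$ for an $R'$-linear category $\cD'$, then
$\rho_\cD=\rho_{\cD'}\circ v^*$.
\end{lemma}

\proof
On $R$-linear categories, functors and natural transformations, the operation
$\cD\otimes_R-$ agrees $R'$-linearly with restriction of scalars followed by
$\cD'\otimes_{R'}-$.
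\qed

\medskip
The algebra that matters here is $E=W\otimes_\Sph k$. It is a $k$-algebra through the
right factor, and is augmented by multiplication.

\begin{lemma}\label{first class}
We have $\HH^0(k/E)=k$ and $\HH^i(k/E)=0$ for all other $i<2p$. The space
$\HH^{2p}(k/E)$ is one-dimensional. It is spanned by the class $u$ of the
extension of $k\otimes_Ek$-modules
$$
k[2p-1]\lra\tau_{\leq 2p-1}(k\otimes_Ek)\lra k.
$$
\end{lemma}

\proof
The groups $\pi_*E$ are the $k$-homology of the integral Eilenberg--MacLane spectrum.
So the augmentation ideal of $E$ starts in degree $2p-2$, with a one-dimensional
group \cite{Milnor 1958}. Passing from an augmented algebra $R$ to $k\otimes_Rk$ moves
this first group up by one degree. Do this twice and dualize.
\qed

\medskip
We normalize $u$ so that it is defined over $\FF_p$. For a $W$-linear category $\cC$,
set $\cC_0=\cC\otimes_Wk$. The category $\cC\otimes_\Sph k=\cC\otimes_WE$ is $E$-linear,
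and its fiber at the augmentation is $\cC_0$.

\begin{definition}
The \emph{obstruction class} of $\cC$ is
$$
c(\cC)=\rho_{\cC\otimes_WE}(u)\in\HH^{2p}(\cC_0/k).
$$
For a possibly derived $W$-scheme $X$ we write $c(X)=c(\Perf(X))$ and $X_0=X\otimes_Wk$.
\end{definition}

This class commutes with extension of the perfect field $k$. Being a natural
transformation, it gives a map $M\to M[2p]$ for each object $M$ of the special fiber.
By construction, these maps are respected by the reduction of any $W$-linear
functor that preserves colimits.

\begin{proposition}\label{necessary}
If $\cC$ lifts to the sphere, then $c(\cC)=0$.
\end{proposition}

\proof
If $\cC=\cD\otimes_\Sph W$, then $\cC\otimes_WE=(\cD\otimes_\Sph k)\otimes_kE$. By
Lemma \ref{base change}, the class $c(\cC)$ comes from $\HH^{2p}(k/k)=0$.
\qed

\medskip
In small dimensions there are no other obstructions. For $d<p$ this is the
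standard argument, compare \cite{KKM 2019}.

\begin{proposition}\label{sufficient}
Let $X$ be smooth and projective over $W$, of relative dimension $d\leq 2p-2$.
If $c(X)=0$, then $X$ lifts to the sphere. In particular, $X$ lifts if $d<p$.
\end{proposition}

\proof
Choose a vector bundle that generates $\Perf(X)$, and let $A$ be its derived
endomorphism algebra. Then $A$ is a perfect $W$-complex. For each $W$-module $M$ of
finite length we have
\begin{equation}\label{bounds}
H^i(A\otimes M)=0\quad(i>d),\qquad \HH^i(A/W;A\otimes M)=0\quad(i>2d),
\end{equation}
as one sees by reducing to $M=k$. We shall lift $A$, as an associative algebra,
through the Postnikov tower $\Sph_j=\tau_{\leq j}\Sph$.

We use the patching theorem (\cite{SAG}, Thm.\ 16.2.0.2). It says that for a fiber
product of connective $E_\infty$-rings along maps surjective on $\pi_0$, the category
of connective modules is the corresponding fiber product of categories. The same then
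holds for modules, and for associative algebras, whose homotopy is bounded below.

First apply this to a trivial square zero extension
$\Lambda=R\oplus Q=R\times_{R\oplus Q[1]}R$, with $Q$ connective. A bounded below
$\Lambda$-algebra $B$ with reduction $\bar B=B\otimes_\Lambda R$ is glued from two copies
of $\bar B$. The two maps $B\otimes_\Lambda R\to B\otimes_\Lambda(R\oplus Q[1])$ differ by a
derivation $\bar B\to\bar B\otimes Q[1]$, and $B\simeq\bar B\otimes_R\Lambda$ if this
derivation is null as an $R$-linear derivation. Such derivations are bimodule maps
out of the fiber of the multiplication $\bar B\otimes_R\bar B\to\bar B$. Their homotopy
classes therefore form a group $D$ that sits in an exact sequence
\begin{equation}\label{derivations}
H^1(\bar B\otimes Q)\lra D\lra\HH^2(\bar B/R;\bar B\otimes Q).
\end{equation}

Suppose that $A$ has been lifted to an $\Sph_{j-1}$-algebra $A_{j-1}$, and that
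$M=\pi_j\Sph$ is nonzero. By \cite{HA}, Corollary 7.4.1.28, we have
$\Sph_j=\Sph_{j-1}\times_\Lambda W$ with $\Lambda=W\oplus M[j+1]$. By patching, the lifting
extends to $\Sph_j$ provided that $B=A_{j-1}\otimes_{\Sph_{j-1}}\Lambda$ is the trivial
deformation of $A$. The outer terms of (\ref{derivations}) are $H^{j+2}(A\otimes M)$
and $\HH^{j+3}(A/W;A\otimes M)$. The first one vanishes by (\ref{bounds}), because
$j+2\geq 2p-1>d$. The second one vanishes for $j>2p-3$, because then $j+3>4p-4\geq 2d$.

There remains the case $j=2p-3$. Here $\Sph_{j-1}=W$ and $M=k$, so we can write instead
$\Sph_j=W\times_\Lambda k$ with $\Lambda=k\oplus k[2p-2]$. The derivation attached to
$B=A\otimes_W\Lambda$ arises by applying $B\otimes_\Lambda-$ to a $\Lambda$-linear derivation
$k\to k[2p-1]$. So its Hochschild class lies in the image of $\HH^{2p}(k/\Lambda)$ under
$\rho_{\Perf(B)}$. The two $\Sph$-algebra maps $W\to\Lambda\leftarrow k$ define a map
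$E\to\Lambda$. By Lemmas \ref{base change} and \ref{first class}, the Hochschild class is
a multiple of $c(X)$, hence zero. By (\ref{derivations}), the derivation is null.

The algebras $A_j$ are uniformly bounded below, so their limit is an $\Sph$-algebra
lifting $A$. Its perfect modules form the desired category. Finally, if $d<p$, then
$c(X)=0$ by (\ref{bounds}).
\qed

\section{Kodaira--Spencer classes and $p$-th powers}

We now compare different liftings of one category from $k$ to $W$. Write
$k[e]=k\otimes_{k[t]}k$, where $t$ acts by zero. This is an exterior algebra on a class
$e$ of homological degree one. Hence $\HH^*(k/k[t])=\Ext^*_{k[e]}(k,k)=k[\tau]$ is a
polynomial ring on a class of degree two.

Let $\cC$ be a $W[t]$-linear category. Its fibers $\cC_{t=0}$ and $\cC_{t=p}$ are
$W$-linear categories with the same reduction modulo $p$. The \emph{Kodaira--Spencer
class} of the family is $\kappa=\rho_{\cC\otimes_Wk}(\tau)$. It lies in the second Hochschild
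cohomology of this common reduction.

\begin{proposition}\label{variation}
There is a scalar $\mu\in k$ such that
$$
c(\cC_{t=p})=c(\cC_{t=0})+\mu\kappa^p
$$
for all $W[t]$-linear categories $\cC$.
\end{proposition}

\proof
The ring $W[t]$ is the base change of the monoid algebra $\Sph[t]$ of the natural
numbers. Thus $E'=W[t]\otimes_\Sph k$ equals $E\otimes_kk[t]$. We augment it by $t\mapsto 0$.
The evaluations $W[t]\to W$ at $0$ and $p$ induce maps $v_0,v_p\colon E'\to E$ of augmented
$k$-algebras. Both are retractions of the inclusion $\iota\colon E\to E'$. Let
$q\colon E'\to k[t]$ be the projection.

All homotopy groups in sight are finite dimensional, so the K\"unneth formula gives
$\HH^*(k/E')=\HH^*(k/E)\otimes k[\tau]$. By Lemma \ref{first class}, the classes $v_0^*u$ and
$(q^*\tau)^p$ form a basis in degree $2p$. The map $\iota^*$ sends the first to $u$ and the
second to zero. Since $\iota^*v_p^*u=u$, we have
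$$
v_p^*u=v_0^*u+\mu\,(q^*\tau)^p
$$
for some $\mu\in k$. Now apply $\rho_{\cC\otimes_\Sph k}$, and use Lemma \ref{base change} for
each of $v_p$, $v_0$ and $q$.
\qed

\medskip
To see that $\mu\neq 0$, we test the formula on hypersurfaces in a point. Let us first
fix notation. For a morphism $Y\to Z$ of derived $k$-schemes, let $\cH_{Y/Z}$ be the
sheaf of Hochschild cochains. It is an algebra in the derived category of $Y$ with
hypercohomology $\HH^*(Y/Z)$, and it is the $\cO_Y$-dual of the sheaf of Hochschild chains.
The chains carry the functorial Hochschild--Kostant--Rosenberg filtration with graded
pieces $\Lambda^iL_{Y/Z}[i]$, see \cite{BMS 2019}, Section 2.2. The unit splits off the
piece $i=0$. So the piece $i=1$ gives a natural map
\begin{equation}\label{hkr}
L_{Y/Z}^\vee[-1]\lra\cH_{Y/Z}.
\end{equation}
Suppose that $Y$ is the derived zero scheme of a section of a line bundle on $Z$, and let
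$N$ be the restriction of that bundle to $Y$. Then $L_{Y/Z}=N^{-1}[1]$, and (\ref{hkr}) is a map
$$
\beta\colon N[-2]\lra\cH_{Y/Z},
$$
compatible with base change in $Z$. Locally, $Y\to Z$ is a base change of the origin in
the affine line, for which $\beta$ is a generator of $k[\tau]$. Hence the powers of $\beta$
give an isomorphism
\begin{equation}\label{relative}
\bigoplus_{j\geq 0}N^j[-2j]\simeq\cH_{Y/Z}.
\end{equation}

For $a\in pW$, let $Y_a$ be the derived zero scheme of $a$ on $\Spec(W)$. Its special fiber
is $\Spec k[e]$, the derived zero scheme of $0$ on $\Spec(k)$. By (\ref{relative}), the even
part of $\HH^*(k[e]/k)$ is $k[\beta]$.

\begin{proposition}\label{point}
There is a nonzero $\lambda\in k$ with $c(Y_{pb})=\lambda b^p\beta^p$ for all $b\in W$.
Moreover, $\beta^p$ acts nontrivially on the $k[e]$-module $k$.
\end{proposition}

\proof
Consider the derived zero scheme of $bt$ on $\Spec W[t]$. Its fibers at $t=p$ and $t=0$ are
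$Y_{pb}$ and $Y_0$. The latter lifts to the sphere, as $\Sph\otimes_{\Sph[t]}\Sph$. For $b=1$, the
Kodaira--Spencer class of this family is $\nu\beta$ for some $\nu\in k$. The general family is
the pullback of this one along $t\mapsto bt$. Restriction along that map multiplies $\tau$
by $b$, so $\kappa=b\nu\beta$ by Lemma \ref{base change}. Propositions \ref{necessary} and
\ref{variation} now give the formula, with $\lambda=\mu\nu^p$.

It remains to show that $c(Y_p)$ acts nontrivially on $k$. We have $Y_p=\Spec(k)$. Its base
change to $E$ is the spectrum of $R=k\otimes_\Sph k$, and $R\otimes_Ek=k[e]$. The bimodule
$k\otimes_Ek$ induces the functor $k[e]\otimes_R-$ on $k[e]$-modules. Evaluating the extension
in Lemma \ref{first class} on the module $k$, we thus obtain a triangle of $k[e]$-modules
$$
k[2p-1]\lra\tau_{\leq 2p-1}(k[e]\otimes_Rk)\lra k\stackrel{c(Y_p)}{\lra}k[2p].
$$
If the last map were zero, there would be a nonzero map $k[e]\otimes_Rk\to k[2p-1]$. By
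adjunction, $\Ext_R^{2p-1}(k,k)\neq 0$. But this group is dual to $\pi_{2p-1}$ of
$k\otimes_Rk=\THH(\FF_p)\otimes_{\FF_p}k$. By B\"okstedt's theorem \cite{Bokstedt 1985},
$\pi_*\THH(\FF_p)$ is a polynomial ring on a class of degree two, a contradiction.
\qed

\medskip
The nonvanishing of $c(Y_p)$ is closely related to Toda's theorem that the mod $p$ Moore
spectrum has no $A_p$-structure \cite{Toda 1968}. Before turning to smooth hypersurfaces,
we note that it rules out bad reduction for regular schemes.

\begin{theorem}\label{regular}
Let $X$ be a regular scheme that is flat, separated and of finite type over $W$. If $X$
lifts to the sphere, then $X$ is smooth over $W$.
\end{theorem}

\proof
We must show that $X_0$ is regular at each closed point $x$. After a finite extension of $k$,
this point is given by a $W$-morphism $Y_p=\Spec(k)\to X$. Let $g\colon\Spec k[e]\to X_0$ be
its reduction. The map $\beta\colon k\to k[2]$ is nonzero, so its fiber is $k[e]$. Hence the
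fiber of $g_*\beta\colon k(x)\to k(x)[2]$ is $k(x)\otimes_{\cO_X}\cO_{X_0}$. This is a perfect complex
on $X_0$, because $X$ is regular. Consequently the fiber of $(g_*\beta)^p$ is perfect too.

The class $c(X)=0$ acts on $k(x)=g_*k$ as $g_*c(Y_p)=\lambda(g_*\beta)^p$. So $(g_*\beta)^p=0$, and
$k(x)$ is a summand of a perfect complex. It follows that $\cO_{X_0,x}$ is regular.
\qed

\begin{remark}
With Minkowski's theorem, it follows that no ring of integers other than $\ZZ$ is the
integral homology of an associative ring spectrum. For $\ZZ[i]$, compare \cite{SVW 1999}.
\end{remark}

\section{The Jacobian ring and Hochschild cohomology}

From now on, $f\in W[x_0,\ldots,x_n]$ is a form of degree $m$ that defines a smooth
hypersurface $X$ in the projective space $P$ over $W$. We assume that its relative dimension
$d=n-1$ is at least $p$. Let
$$
J=(f,\partial_0f,\ldots,\partial_nf)\subset k[x_0,\ldots,x_n]
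$$
be the Jacobian ideal of $X_0$. Write $T$ for the tangent sheaf of $X_0$ and
$N=\cO_{X_0}(m)$ for its normal sheaf. Unless indicated otherwise, cohomology is taken on $X_0$.

Set $\cH=\cH_{X_0/k}$. Its cohomology sheaves form the exterior algebra $\Lambda^*T$. We again
write $\beta$ for the composite $N[-2]\to\cH_{X_0/P_0}\to\cH$. A form $g$ of degree $pm$ over $k$
is a section of $N^p$, and so gives a class $g\beta^p\in\HH^{2p}(X_0/k)$. The task of this section
is to decide when this class vanishes. Some care is needed, because the
Hochschild--Kostant--Rosenberg decomposition is not available for $d>p$.

Let $\theta\in H^1(T\otimes N^{-1})$ be the class of the normal sequence. We write $\tau^{\leq i}$
for cohomological truncation.

\begin{lemma}\label{symbol}
If $g\in J$, then $g\beta^p=0$. In general, $g\beta^p$ comes from a class in
$H^{2p}(\tau^{\leq p}\cH)$ whose image in $H^p(\Lambda^pT)$ is $\pm g\theta^p$.
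\end{lemma}

\proof
The map $L_{X_0/k}\to L_{X_0/P_0}$ is the class of the conormal sequence. By naturality of
(\ref{hkr}), the map $\beta$ therefore factors as
$$
N[-2]\stackrel{\pm\theta}{\lra}T[-1]\lra\cH.
$$
So $\beta^p$ is the composite of $\pm\theta^{\otimes p}$ and the multiplication $T^{\otimes p}[-p]\to\cH$.
The latter factors through $\tau^{\leq p}\cH$ and induces the wedge product on the $p$-th
cohomology sheaf. This proves the second assertion. For the first, note that $\partial_if$ is
the image of the section $\partial_i$ of $T_{P_0}(-1)$. Hence $\partial_if\cdot\theta=0$, and
$g\theta^{\otimes p}=0$ for $g\in J$.
\qed

\medskip
Let $V^b_j$ be the restriction of $\Lambda^bT_{P_0}(jm)$ to $X_0$. The normal sequence gives exact
sequences
\begin{equation}\label{wedge}
0\lra\Lambda^bT\otimes N^j\lra V^b_j\lra\Lambda^{b-1}T\otimes N^{j+1}\lra 0,
\end{equation}
whose connecting maps are, up to sign, multiplication by $\theta$.

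\begin{lemma}\label{bott}
Suppose $H^a(V^b_j)\neq 0$ with $0<a<d$. Then either $a+b=d+1$ and $jm=-(d+2)$, or $a+b=d$ and
$(j-1)m=-(d+2)$. Moreover, $H^0(V^b_j)=0$ if $jm<-(d+2)$.
\end{lemma}

\proof
We have $\Lambda^bT_{P_0}=\Omega_{P_0}^{n-b}(d+2)$. Bott's formula holds in all characteristics
(\cite{Deligne 1973}, Thm.\ 1.1). It says that $H^a(P_0,\Omega^r(l))$ vanishes for $0<a<n$ unless
$l=0$ and $a=r$, and that it vanishes for $a=0$ and $l<0$. Now use the resolution of $V^b_j$ by
$\Lambda^bT_{P_0}((j-1)m)\to\Lambda^bT_{P_0}(jm)$.
\qed

\medskip
We shall also use that the Hodge numbers of a smooth hypersurface depend only on its degree
and dimension, and not on the characteristic \cite{Deligne 1973}.

\begin{lemma}\label{griffiths}
If $g\theta^p=0$ in $H^p(\Lambda^pT)$, then $g\in J$.
\end{lemma}

\proof
Since $d\geq 2$, the groups $H^1(\cO(l))$ vanish and all sections of $\cO_{X_0}(l)$ are given by
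forms. By the Euler sequence, the cokernel of $H^0(V^1_{p-1})\to H^0(N^p)$ is thus
$(k[x]/J)_{pm}$. The map $g\mapsto g\theta^p$ factors into connecting maps
$$
(k[x]/J)_{pm}\hookrightarrow H^1(T\otimes N^{p-1})\lra H^2(\Lambda^2T\otimes N^{p-2})\lra\cdots\lra H^p(\Lambda^pT).
$$
For $2\leq i\leq p$, the $i$-th arrow is injective if $H^{i-1}(V^i_{p-i})=0$. By Lemma \ref{bott},
this holds unless $m=d+2$ and $d=2p-1$.

In that case, Lemma \ref{bott} gives $H^i(V^i_{p-i})=0$ for $1\leq i\leq p$, so all arrows are
surjective. The degree $m=2p+1$ is prime to $p$. Hence $J$ is generated by the regular sequence
of partial derivatives, and has the same Hilbert function as in characteristic zero. The
dimension of $H^p(\Lambda^pT)=H^p(\Omega^{p-1})$ is also the same as in characteristic zero. There,
source and target have equal dimension by Griffiths \cite{Griffiths 1969}. So the composite
is bijective.
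\qed

\begin{proposition}\label{injective}
Suppose $d\leq 2p-2$ or $m\geq d+2$. If $g\beta^p$ lies in the image of
$H^{2p}(\cO)\to\HH^{2p}(X_0/k)$, then $g\in J$.
\end{proposition}

\proof
The map from $H^{2p}(\cO)$ factors through $H^{2p}(\tau^{\leq p}\cH)$, and its composite to
$H^p(\Lambda^pT)$ is zero. By Lemmas \ref{symbol} and \ref{griffiths}, it is therefore enough to
show that $H^{2p}(\tau^{\leq p}\cH)\to H^{2p}(\cH)$ is injective.

First suppose $m=d+2$. Then $\Lambda^bT=\Omega^{d-b}$, so the total dimension of
$\bigoplus H^a(\Lambda^bT)$ is the same as for the generic fiber of $X$. In characteristic zero,
it equals the total dimension of Hochschild cohomology. The Hochschild cochains of $X$ form a
perfect $W$-complex that commutes with base change, so the latter dimension cannot drop on the
special fiber. Hence the spectral sequence $H^a(\Lambda^bT)\Rightarrow H^{a+b}(\cH)$ degenerates,
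and injectivity follows.

In the other cases we check that $H^a(\Lambda^bT)=0$ whenever $a+b=2p-1$ and $p<b\leq d$, which
also gives injectivity. Consider the connecting maps
$$
H^{a+i}(\Lambda^{b+i}T\otimes N^{-i})\lra H^{a+i+1}(\Lambda^{b+i+1}T\otimes N^{-i-1}),\qquad 0\leq i\leq d-b.
$$
The last target is zero, so it suffices to see that each $H^{a+i}(V^{b+i+1}_{-i-1})$ vanishes.
Note that $a+i<d$, because $a<b$. If $d\leq 2p-2$, then $a\geq 1$ and $a+b+2i+1\geq d+2$. If
$m>d+2$, then $(-i-1)m<-(d+2)$. In both cases Lemma \ref{bott} applies.
\qed

\section{The lifting criterion for hypersurfaces}

We keep the notation of Section 3; in particular $d\geq p$. Let $\varphi$ be the endomorphism of
$W[x_0,\ldots,x_n]$ that acts as the Frobenius $\sigma$ on $W$ and sends $x_i$ to $x_i^p$. The
\emph{$p$-derivative} of $f$ is the form
$$
\delta(f)=\frac{\varphi(f)-f^p}{p}
$$
of degree $pm$. We use the same symbol for its reduction modulo $p$.

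\begin{proposition}\label{formula}
We have $c(X)=\lambda\,\delta(f)\beta^p$ modulo the image of $H^{2p}(\cO)$, where $\lambda\neq 0$ is the
scalar from Proposition \ref{point}.
\end{proposition}

\proof
We may assume that $k$ is algebraically closed. The projective space $P$ is the base change of
the flat projective space $P_\Sph$, which is glued from monoid algebras (\cite{SAG}, Section 5.4.1).
Hence
$$
P\otimes_WE=P_\Sph\otimes_\Sph E=P_0\times_k\Spec(E).
$$
So $X\otimes_WE$ is a spectral scheme over this product, and $u$ acts $P_0$-linearly on
$\Perf(X_0)$. In other words, $c(X)$ is the image of a class $c(X/P)\in\HH^{2p}(X_0/P_0)$.

By (\ref{relative}), this group is $\bigoplus_jH^{2p-2j}(N^j)$. For $j\geq 1$, the sheaf
$N^j=\cO_{X_0}(jm)$ has no higher cohomology. Therefore $c(X/P)=g\beta^p$ modulo $H^{2p}(\cO)$, for a
unique section $g$ of $N^p$. Since $X_0$ is reduced, we may determine $g$ by its values at
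closed points.

Let $y=(1:y_1:\ldots:y_n)$ be such a point; the other charts are treated alike. We trivialize
$\cO(1)$ by $x_0$. The Teichm\"uller point $[y]=(1:[y_1]:\ldots:[y_n])$ of $P$ comes from an
$\Sph$-point of $P_\Sph$. Indeed, the spherical Witt vectors of the perfect ring $k[t^{1/p^\infty}]$
are the $p$-completion of $\Sph[t^{1/p^\infty}]$. By functoriality, $t\mapsto y_i$ thus induces an
$E_\infty$-map $\Sph[t]\to\Sph$ with $t\mapsto[y_i]$.

It follows that the base change of $[y]$ to $E$ is the constant section
$\{y\}\times\Spec(E)$. So the restriction of $c(X/P)$ along $y\colon\Spec(k)\to P_0$ is the
obstruction class of the derived fiber of $X\to P$ over $[y]$. This fiber is $Y_{pb}$, where
$pb=f([y])$. Proposition \ref{point} gives $g(y)=\lambda b^p$. On the other hand,
$\varphi(f)([y])=\sigma(f([y]))$, so
$$
\delta(f)([y])=\sigma(b)-p^{p-1}b^p\equiv b^p\pmod p.
$$
We conclude that $g=\lambda\,\delta(f)$.
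\qed

\medskip
We now reach the main result.

\begin{theorem}\label{main}
Let $X$ be a smooth projective hypersurface over $W$ of dimension $d\geq p$ and degree $m$, with
equation $f$ and Jacobian ideal $J\subset k[x_0,\ldots,x_n]$.
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item Suppose $d\leq 2p-2$. Then $X$ lifts to the sphere if and only if $\delta(f)\in J$.
\item Suppose $m\geq d+2$. If $X$ lifts to the sphere, then $\delta(f)\in J$.
\end{enumerate}
\end{theorem}

\proof
If $X$ lifts, then $c(X)=0$ by Proposition \ref{necessary}. In both cases, Propositions
\ref{formula} and \ref{injective} give $\delta(f)\in J$.

Conversely, suppose $d\leq 2p-2$ and $\delta(f)\in J$. Then $H^{2p}(\cO)=0$, so $c(X)=0$ by
Proposition \ref{formula} and Lemma \ref{symbol}. By Proposition \ref{sufficient}, $X$ lifts.
\qed

\begin{example}
Let $m=d+2$ be prime to $p$, and consider the Dwork pencil
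$$
f=x_0^m+\cdots+x_n^m-mzw,\qquad w=x_0\cdots x_n,
$$
where $z\in W$ and $z^m\not\equiv 1$ modulo $p$. The partial derivatives form a regular sequence
modulo $p$, so $W[x]/(\partial_0f,\ldots,\partial_nf)$ is flat over $W$. In this ring we have $x_i^m=zw$
and $f=0$, hence $\varphi(f)=m(z^p-\sigma(z))w^p$. Dividing by $p$, we find
$$
\delta(f)\equiv m\,\frac{z^p-\sigma(z)}{p}\,w^p\pmod J.
$$

Next we check that $w^p\notin J$. Let $G\subset\mu_m^{n+1}$ be the group of diagonal substitutions
fixing $w$. Its order is prime to $p$, and its polynomial invariants are generated by $w$ and the
$x_i^m$. So the invariants of $k[x]/J$ are generated by $w$. By the Koszul resolution, their
Hilbert function does not depend on $z$. For $z=0$ they form the ring $k[w]/(w^{m-1})$, and
$p\leq m-2$.

Thus the member with parameter $z$ can lift to the sphere only if $\sigma(z)\equiv z^p$ modulo $p^2$,
that is, only if $z$ is a Teichm\"uller element modulo $p^2$. For $d\leq 2p-2$ the converse holds.
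In particular, over $\ZZ_3$ the first of the two quintic threefolds
$$
x_0^5+\cdots+x_4^5=0\qquad\text{and}\qquad x_0^5+\cdots+x_4^5+3x_0x_1x_2x_3x_4=0
$$
lifts to the $3$-complete sphere, and the second does not.
\end{example}

The Witt components of the coefficients identify forms of degree $m$ modulo $p^2$ with the
$k$-points of an affine space. This gives a meaning to the word \emph{general}.

\begin{corollary}
Let $k$ be algebraically closed and $p\leq d$. Suppose that $m\geq d+2$ is prime to $p$, and that
$(d+2)\lfloor(m-2)/p\rfloor\geq m$. Then a general hypersurface over $W$ of dimension $d$ and degree
$m$ does not lift to the sphere.
\end{corollary}

\proof
On the open set of smooth hypersurfaces, the spaces $(k[x]/J)_{pm}$ form a vector bundle, and
$\delta(f)$ is an algebraic section of it. By Theorem \ref{main}, it suffices to find one point
where this section is nonzero.

For the Fermat form $h=\sum x_i^m$ we have $J=(x_0^{m-1},\ldots,x_n^{m-1})$. This ideal contains
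$\delta(h)$, which is a form in the $x_i^m$. By assumption, there is a monomial $g$ of degree $m$
whose exponents are at most $(m-2)/p$. Then $\delta(h+pg)\equiv\delta(h)+g^p$ modulo $p$, and
$g^p\notin J$.
\qed

\medskip
The numerical condition holds for $m=d+2$ and for all large $m$. So the bound $d<p$ for automatic
lifting in Proposition \ref{sufficient} is sharp at every prime.

\begin{remark}
The polynomial $\delta(f)$ also governs liftings of Frobenius. The affine hypersurface $f=0$ has a
Frobenius lift modulo $p^2$ precisely when
$\delta(f)\in(f,(\partial_0f)^p,\ldots,(\partial_nf)^p)$, compare \cite{Zdanowicz 2018}. The condition in
Theorem \ref{main} is weaker, since the partial derivatives enter to the first power.
\end{remark}

\begin{question}
Do hypersurfaces with $\delta(f)\in J$ lift to the sphere for $d>2p-2$ as well, or do the higher
stable stems impose further conditions? For an arbitrary smooth $W$-scheme, does $c(X)$ agree
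with the class in $H^p(\Lambda^pT)$ by which Petrov \cite{Petrov 2023} describes the Sen operator?
\end{question}

\end{document}
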